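\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\hs}{\mathrm{HS}}

\begin{document}
\title[An inverse theorem for approximate group actions]{An inverse theorem for approximate group actions:\\ Small agreement and bounded exponent}
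\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study functions from a finite group into a symmetric group that obey the action axiom with a small probability $\eps$. Within a class of finite groups, all such functions correlate with genuine actions (up to a fixed permutation) if and only if the class has bounded exponent. In that case the correlation is at least $\eps^{O(\log\log(1/\eps))}$, and for abelian groups it is $\eps^{O(1)}$. Moreover, a short list of actions accounts for nearly all of the agreement. For each finite group, we show that this decoding problem is polynomially equivalent to the Freiman--Ruzsa problem for its approximate subgroups.
\end{abstract}

\maketitle

\section{Introduction}

In 2017, Gowers and Hatami \cite{GH} published two theorems about a function $f$ from a finite group into a unitary group. Their \emph{stability theorem} assumes that $f$ is almost multiplicative, and finds a nearby representation of slightly larger dimension. Their \emph{inverse theorem} assumes only a small positive amount of multiplicativity, measured by a Gowers norm. It finds a representation of comparable dimension that correlates with $f$, after multiplication by fixed matrices.

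Becker and Chapman proved the counterpart of the first theorem for permutations. Let $\Gamma$ be a finite group, $[n]=\{1,\dots,n\}$ and $N\geq n$. For functions $f\colon\Gamma\to\Sym(n)$ and $a\colon\Gamma\to\Sym(N)$, define the \emph{agreement} and the \emph{correlation} by
\[
\agr(f)=\Pr_{\gamma_1,\gamma_2\in\Gamma,\ x\in[n]}\bigl[f(\gamma_1)f(\gamma_2)x=f(\gamma_1\gamma_2)x\bigr],\qquad
\cor(f,a)=\Pr_{\gamma\in\Gamma,\ x\in[n]}\bigl[f(\gamma)x=a(\gamma)x\bigr].
\]
For finite groups, their probabilistic stability theorem gives the following.

\begin{thm*}[Becker and Chapman 2020, \cite{BC}]
If $\agr(f)=1-\delta$, then there is a homomorphism $h\colon\Gamma\to\Sym(N)$ with $n\leq N\leq(1+O(\delta))n$ and $\cor(f,h)\geq1-O(\delta)$. The implied constants are absolute.
\end{thm*}

The proof rests on majority votes, and says nothing when the axiom fails most of the time. This paper is about the missing counterpart of the second theorem. An \emph{affine action} of \emph{degree} $N$ is a function $\gamma\mapsto\sigma h(\gamma)$, where $h\colon\Gamma\to\Sym(N)$ is a homomorphism and $\sigma\in\Sym(N)$ is fixed.

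\begin{problem*}
Suppose that $\agr(f)\geq\eps$. Must $f$ correlate with an affine action of degree comparable to $n$, with bounds independent of $n$ and $|\Gamma|$?
\end{problem*}

Unlike the three theorems above, the answer depends on the structure of $\Gamma$. The next two results determine it. We say that $\Gamma$ \emph{has exponent $r$} if $\gamma^r=1$ for all $\gamma\in\Gamma$.

\begin{thm}[Inverse theorem for approximate actions]\label{thm:main}
Let $\Gamma$ be a finite group of exponent $r$, and let $f\colon\Gamma\to\Sym(n)$ satisfy $\agr(f)\geq\eps$, where $0<\eps\leq1/3$. Then there is an affine action $a$ of degree $N$ such that
\[
n\leq N\leq Ln,\qquad\cor(f,a)\geq1/L,\qquad L=(1/\eps)^{C_r\log\log(1/\eps)},
\]
where $C_r$ depends only on $r$. If $\Gamma$ is abelian, one can take $L=(1/\eps)^{C_r}$.
\end{thm}

\begin{thm}[Bounded exponent is necessary]\label{thm:negative}
Let $\Gamma$ be a finite group with an element of order $q$. Then there are $n$ and $f\colon\Gamma\to\Sym(n)$ such that $\agr(f)\geq1/2$, while $\cor(f,a)\leq3/\sqrt q$ for every affine action $a$ of every degree $N\geq n$.
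\end{thm}

Thus a class of finite groups satisfies an inverse theorem in permutations exactly when its exponent is bounded.

\subsection{Testing and list decoding}

The tester of \cite{BC} samples a triple $(\gamma_1,\gamma_2,x)$ and \emph{accepts} if the action axiom holds there. Theorem \ref{thm:main} says that, in bounded exponent, this three-query test is meaningful at every positive acceptance probability.

At small agreement, $f$ may be pieced together from several unrelated actions, so one would like to find all of them. A list of affine actions \emph{explains} a pair $(\gamma,y)\in\Gamma\times[n]$ if $f(\gamma)y=a(\gamma)y$ for some $a$ in the list. It \emph{$\eps$-decodes} $f$ if
\[
\Pr_{\gamma_1,\gamma_2,x}\bigl[(\gamma_1,\gamma_2,x)\text{ is accepted and }(\gamma_1,f(\gamma_2)x)\text{ is not explained}\bigr]\leq\eps .
\]
Let $\Dec_\Gamma(K)$ be the least $L\geq1$ such that, for all $n$, every $f\colon\Gamma\to\Sym(n)$ is $\frac1K$-decoded by at most $L$ affine actions with degrees in $[n,Ln]$.

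\subsection{Decoding and approximate subgroups}

A \emph{$K$-approximate subgroup} is a finite symmetric set $A\ni1$ such that $A^2$ is covered by at most $K$ left translates of $A$. Let $\Fr_\Gamma(K)$ be the least $L$ such that for every $K$-approximate subgroup $A$ of $\Gamma$ there is a coset $\gamma H$ of a subgroup with $|A\cap\gamma H|\geq\max\{|A|,|H|\}/L$.

\begin{thm}[Decoding is equivalent to the Freiman--Ruzsa problem]\label{thm:equiv}
There is an absolute constant $C$ such that for every finite group $\Gamma$ and every $K\geq3$,
\[
\Dec_\Gamma(K)\leq\bigl(K\Fr_\Gamma(K^C)\bigr)^C\qquad\text{and}\qquad\Fr_\Gamma(K)\leq K^{C}\Dec_\Gamma(K^{C}).
\]
\end{thm}

For abelian groups, the required bound on $\Fr_\Gamma$ is the solution of Marton's conjecture.

\begin{thm*}[Gowers, Green, Manners and Tao 2024, \cite{GGMT}]
Let $A$ be a finite nonempty subset of an abelian group of exponent $r$, with $|A+A|\leq K|A|$. Then $A$ is covered by $(2K)^{O(r^3)}$ cosets of a subgroup of size at most $|A|$.
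\end{thm*}

For general groups of exponent $r$, Hrushovski \cite{Hr} bounded $\Fr_\Gamma(K)$ ineffectively in terms of $K$ and $r$; see also \cite[Theorem 6.15]{BGT}. Jing, Kong and Roy \cite{JKR} asked for an effective argument that avoids Lie models. Quantitative forms of the general structure theorem of \cite{BGT} appear in the recent preprints \cite{Q1,Q2}, the latter with quasi-polynomial bounds. Polynomial bounds for nilpotent groups of bounded class and exponent appear in \cite{Nil}. The rate in Theorem \ref{thm:main} needs the following estimate, for which we give a self-contained proof. Here $\Gamma$ may be infinite.

\begin{thm}[Small doubling in bounded exponent]\label{thm:freiman}
Let $\Gamma$ be a group of exponent $r$, and let $A\subset\Gamma$ be finite and nonempty with $|A^2|\leq K|A|$, $K\geq3$. Then $A$ is covered by at most $L$ left cosets of a subgroup of size at most $L|A|$, where $L=K^{O_r(\log\log K)}$.
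\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a list that $\frac\eps2$-decodes $f$. The pair $(\gamma_1,f(\gamma_2)x)$ is uniform in $\Gamma\times[n]$, so the list explains at least an $\eps/2$ fraction of all pairs. One of its members therefore has correlation at least $\eps/(2\Dec_\Gamma(2/\eps))$ with $f$. Bound $\Dec_\Gamma(2/\eps)$ by Theorem \ref{thm:equiv}, together with Theorem \ref{thm:freiman} or, in the abelian case, \cite{GGMT}.
\end{proof}

The resulting picture, for finite groups, is as follows.
\begin{center}
\begin{tabular}{lll}
\textbf{Abelian of exponent $r$:} & $\Dec_\Gamma(K)\leq K^{O_r(1)}$ & \ref{thm:equiv}, \cite{GGMT}\\
\textbf{Exponent $r$:} & $\Dec_\Gamma(K)\leq K^{O_r(\log\log K)}$ & \ref{thm:equiv}, \ref{thm:freiman}\\
\textbf{With an element of order $q$:} & $\Dec_\Gamma(4)\geq\sqrt q/12$ & \ref{thm:negative}
\end{tabular}
\end{center}
We were not able to remove the factor $\log\log K$. By Theorem \ref{thm:equiv}, removing it is equivalent to the nonabelian form of Marton's conjecture for finite groups.

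\begin{problem}
Is $\Dec_\Gamma(K)\leq K^{O_r(1)}$ for all finite groups $\Gamma$ of exponent $r$?
\end{problem}

\subsection{Plan of the paper and remarks on the proofs}

Section \ref{sec:equiv} proves Theorem \ref{thm:equiv}. The fibres of an orbit map $t\mapsto f(t)x$ determine a positive definite function on $\Gamma$, which serves as an approximate stabilizer. Replacing it by a subgroup produces one orbit of the action we seek.

Sections \ref{sec:entropy} and \ref{sec:exact} prove Theorem \ref{thm:freiman}. The former works in any group and finds a vector with many almost-periods. It is an entropic relative of the lemmas of Sanders \cite{Sa} and Croot--Sisask \cite{CS}. Minimizing an entropy functional, and comparing a product with the corresponding fibre, are ideas from \cite{GGMT}. In place of their fibring inequality we use Lemma \ref{lem:split}, which does not need commutativity. Section \ref{sec:exact} turns almost-periods into a subgroup. There we confine a nearly harmonic cocycle to a space of small dimension, adapting the proofs of Gromov's theorem by Kleiner \cite{Kl}, Shalom--Tao \cite{ST} and especially Ozawa \cite{Oz}. The exponent enters through Appendix \ref{sec:jordan}. It contains a robust version, up to the base of the exponential, of the Herzog--Praeger bound $r^k$ on the order of a subgroup of $\mathrm{GL}_k(\mathbb C)$ of exponent $r$ \cite{HP}.

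Section \ref{sec:negative} proves Theorem \ref{thm:negative} by rounding rotations of a circle. Discretized Lie groups play a similar role in the work of Gowers and Long on partial associativity \cite{GL}.

\section{Approximate actions and approximate subgroups}\label{sec:equiv}

In this section $\Gamma$ is finite. We use K\H onig's theorem that the edges of a bipartite graph of maximal degree at most $\Delta$ split into $\Delta$ matchings. We also use Tao's noncommutative Balog--Szemer\'edi--Gowers theorem. Norms and convolutions refer to counting measure.

\begin{thm}[{\cite[Section 5]{Tao}}]\label{thm:bsg}
Let $K\geq2$ and let $\emptyset\neq S\subset\Gamma$ satisfy $\|1_S*1_S\|_2^2\geq|S|^3/K$. Then there are a $K^{O(1)}$-approximate subgroup $A$ and $\gamma\in\Gamma$ with $|A|\leq K^{O(1)}|S|$ and $|S\cap\gamma A|\geq K^{-O(1)}|S|$.
\end{thm}

\subsection{Finding one orbit}

Fix $f\colon\Gamma\to\Sym(n)$. For $W\subset\Gamma\times[n]$, let $\agr(f;W)$ be the probability that $(\gamma_1,\gamma_2,x)$ is accepted and $(\gamma_1,f(\gamma_2)x)\in W$.

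\begin{prop}\label{prop:orbit}
Let $0<\eps\leq1/3$ and $\agr(f;W)\geq\eps$. Put $L=\Fr_\Gamma(\eps^{-C})$ for a large absolute constant $C$. Then there are a subgroup $H$, sets $P,P'\subset[n]$ and injections $\iota\colon P\to\Gamma/H$ and $\iota'\colon P'\to\Gamma/H$ such that at least $(\eps/L)^{O(1)}|\Gamma|\,[\Gamma:H]$ pairs $(\gamma,y)\in W$ satisfy
\begin{equation}\label{eq:orbit}
y\in P,\qquad f(\gamma)y\in P',\qquad\iota'(f(\gamma)y)=\gamma\iota(y).
\end{equation}
\end{prop}

\begin{proof}
For a point $x$, write $\varphi(t)=f(t)x$ and attach to each $(\gamma,y)\in W$ the \emph{block}
\[
B(\gamma,y)=\{t\in\Gamma\mid\varphi(t)=y,\ \varphi(\gamma t)=f(\gamma)y\}.
\]
Blocks are always counted together with their labels $(\gamma,y)$. Those with the same $\gamma$ are disjoint. By hypothesis we can fix $x$ so that their sizes sum to at least $\eps|\Gamma|^2$. Put $\delta=\eps/4$, and call a nonempty block \emph{thick} if its size is at least $\delta\max\{|\varphi^{-1}(y)|,|\varphi^{-1}(f(\gamma)y)|\}$. As $f(\gamma)$ is a bijection, the other blocks have total size at most $2\delta|\Gamma|^2$. So the thick ones have total size at least $2\delta|\Gamma|^2$.

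\emph{An approximate stabilizer.} Let $Q(t)=\{s\mid\varphi(ts)=\varphi(t)\}$. Define $R(\gamma,t)=t^{-1}B(\gamma,y)$ if $t$ lies in a thick block $B(\gamma,y)$, and $R(\gamma,t)=\emptyset$ otherwise. Then $R(\gamma,t)\subset Q(t)\cap Q(\gamma t)$, and a nonempty $R(\gamma,t)$ has density at least $\delta$ in both sets. Two applications of the Cauchy--Schwarz inequality give
\[
\EE_{t,\gamma,\gamma'}\frac{|R(\gamma,t)\cap R(\gamma',t)|}{|Q(t)|}\geq\Bigl(\EE_{t,\gamma}\frac{|R(\gamma,t)|}{|Q(t)|}\Bigr)^2\geq\delta^4 .
\]
The element $\gamma't$ is independent of $(\gamma,t)$. Fix a value $t_0$ of it for which the conditional expectation is at least $\delta^4$, and put $q=|Q(t_0)|$. Only those $t$ with $\delta q\leq|Q(t)|\leq q/\delta$ contribute. Let $\calB$ be the family of thick blocks $B(\gamma,y)$ with $\delta q\leq|\varphi^{-1}(y)|\leq q/\delta$, and set
\[
w(s)=|\Gamma|^{-2}\sum_{B\in\calB}|B\cap Bs^{-1}|.
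\]
This is a positive definite function, and
\[
0\leq w\leq1,\qquad\|w\|_1\leq q/\delta,\qquad\sum_{s\in Q(t_0)}w(s)\geq\delta^5q .
\]
In particular $\|w\|_2^2\geq\delta^{10}q$. Convolution by $w$ is a positive operator, and its first, second and fourth powers have normalized traces $w(1)$, $\|w\|_2^2$ and $\|w*w\|_2^2$. By H\"older's inequality, $\|w*w\|_2^2\geq\|w\|_2^6\geq\delta^{30}q^3$.

Let $\theta=\delta^{33}/16$ and $S=\{s\mid w(s)\geq\theta\}$. Replacing $w$ by $w1_S$ changes $w*w$ by at most $2\|w1_{\Gamma\setminus S}\|_2\|w\|_1\leq2\theta^{1/2}(q/\delta)^{3/2}=\frac12\delta^{15}q^{3/2}$ in $\ell^2$. Hence
\[
|S|^3\geq\|1_S*1_S\|_2^2\geq\delta^{30}q^3/4,\qquad|S|\leq q/(\delta\theta).
\]

\emph{A subgroup.} Theorem \ref{thm:bsg} gives an $\eps^{-C}$-approximate subgroup $A$, of size within a factor $\eps^{-O(1)}$ of $q$, with a left translate that contains $\eps^{O(1)}q$ elements of $S$. Take $H$ from the definition of $\Fr_\Gamma$. Then $|H|$ is within a factor $(L/\eps)^{O(1)}$ of $q$, and $|A^2\cap H|\geq|A|/L$. Every left coset of $H$ that meets $A$ thus contains at least $|A|/L$ elements of $A^3$, so there are at most $\eps^{-2C}L$ such cosets. Consequently, the average of $w$ on some coset $bH$ is at least $(\eps/L)^{O(1)}$.

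Write $w(s)=\langle\pi(s)v,v\rangle$ with $\pi$ unitary and $\|v\|\leq1$, and let $v_H$ be the average of $\pi(s)v$ over $s\in H$. The average of $w$ on $bH$ is at most $\|v_H\|$, and its average on $H$ is $\|v_H\|^2$. So there is $\kappa\geq(\eps/L)^{O(1)}$ with
\[
|\Gamma|^{-2}\sum_{B\in\calB}\ \sum_{c\in\Gamma/H}|B\cap c|^2=\sum_{s\in H}w(s)\geq2\kappa|H|.
\]
Call $(\gamma,y,c)$ \emph{heavy} if $B(\gamma,y)\in\calB$ and $|B(\gamma,y)\cap c|\geq\kappa|H|$. The other terms contribute at most $\kappa|H|$ to the left side, so there are at least $\kappa|\Gamma|\,[\Gamma:H]$ heavy triples.

\emph{The injections.} Join $y\in[n]$ to $c\in\Gamma/H$ if $|\varphi^{-1}(y)\cap c|\geq\kappa|H|$ and $|\varphi^{-1}(y)|\leq q/\delta^2$. This bipartite graph has maximal degree $\Delta\leq(L/\eps)^{O(1)}$. If $(\gamma,y,c)$ is heavy, then $(y,c)$ and $(f(\gamma)y,\gamma c)$ are both edges. Split the edges into $\Delta$ matchings. For some two of them, $\iota$ and $\iota'$ (possibly equal), at least a $\Delta^{-2}$ fraction of the heavy triples have their first edge in $\iota$ and their second in $\iota'$. These triples have distinct pairs $(\gamma,y)$, because $c=\iota(y)$, and they satisfy \eqref{eq:orbit}.
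\end{proof}

\subsection{Proof of the first inequality in Theorem \ref{thm:equiv}}

Put $\eps=1/K$, and let $\eta\leq1$ be the factor $(\cdot)^{O(1)}$ that Proposition \ref{prop:orbit} provides for $\eps/2$. Suppose that $\agr(f;W)\geq\eps$. We construct data $(H_i,P_i,P_i',\iota_i,\iota_i')$ one after another, with the $P_i$ pairwise disjoint and the $P'_i$ pairwise disjoint. Let $m=\sum_i[\Gamma:H_i]$, summed over the data found so far.

As long as $m<\eps n/4$, delete from $W$ the pairs with $y\in\bigcup P_i$ or $f(\gamma)y\in\bigcup P_i'$. This lowers $\agr(f;W)$ by at most $2m/n\leq\eps/2$. Apply Proposition \ref{prop:orbit} to the remaining pairs. The new sets $P$ and $P'$ can be made disjoint from their predecessors without losing any pair counted there. Each new index is at most $n/\eta$, since there are only $|\Gamma|n$ pairs. The process therefore ends with $\eps n/4\leq m\leq2n/\eta$.

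Let $Y$ be the disjoint union of the $\Gamma$-sets $\Gamma/H_i$ and of $n$ fixed points, and let $N=|Y|\leq3n/\eta$. Extend $\bigcup\iota_i$ and $\bigcup\iota_i'$ to bijections $\iota,\iota'\colon[N]\to Y$. Then $a(\gamma)=\iota'^{-1}\circ\gamma\circ\iota$ is an affine action, and it explains at least $\eta|\Gamma|m\geq\eta\eps|\Gamma|n/4$ pairs of $W$.

Start with the empty list, and apply this construction repeatedly to the set $W$ of unexplained pairs. After at most $4/(\eta\eps)$ rounds we have $\agr(f;W)<\eps$, as required.\qed

\subsection{Proof of the second inequality in Theorem \ref{thm:equiv}}

We may assume that $|\Gamma|\geq6$, since $\Fr_\Gamma(K)\leq|\Gamma|$. Let $A$ be a $K$-approximate subgroup, and let $t_1A,\dots,t_nA$ be a maximal family of disjoint translates. Then $n\leq|\Gamma|/|A|$ and $\Gamma=\bigcup t_iA^2$. For $\gamma\in\Gamma$, let $G_\gamma$ be the bipartite graph of pairs $(i,j)$ with $\gamma t_i\in t_jA^4$. Its degrees are at most $|A^5|/|A|$, and hence at most $\Delta=\lfloor K^4\rfloor$. Split $G_\gamma$ into $\Delta$ matchings, pick one at random, independently for each $\gamma$, and extend it to a permutation $f(\gamma)$.

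Given $(\gamma_1,\gamma_2,i)$, choose $j$ and $k$ with $\gamma_2t_i\in t_jA^2$ and $\gamma_1t_j\in t_kA^2$. Then $(i,j)\in G_{\gamma_2}$, $(j,k)\in G_{\gamma_1}$ and $(i,k)\in G_{\gamma_1\gamma_2}$. For at least half of the triples the three group elements are distinct, and then all three edges are picked with probability $\Delta^{-3}$. So for some $f$, at least a $2K^{-14}$ fraction of the triples are accepted and have $(j,f(\gamma_1)j)\in G_{\gamma_1}$, where $j=f(\gamma_2)i$.

Decode $f$ with error $K^{-14}$. We obtain an affine action $\sigma h$, a point $i$ and a set $E\subset\Gamma$ of density at least $\eta=K^{-14}/\Dec_\Gamma(K^{14})$, such that $\sigma h(\gamma)i=f(\gamma)i$ and $\gamma t_i\in t_{f(\gamma)i}A^4$ for $\gamma\in E$. Let $H_0$ be the stabilizer of $i$ under $h$, and $H=t_i^{-1}H_0t_i$. On $E$, the map $\gamma\mapsto f(\gamma)i$ takes at most $\min\{n,[\Gamma:H]\}$ values, so it has a fibre $F$ with $|F|\geq\eta\max\{|A|,|H|\}$. The set $Ft_i$ lies in a left coset of $H$ and in a left translate of $A^4$. Since $A^4$ is covered by $K^3$ left translates of $A$, some left coset of $H$ contains at least $K^{-3}|F|$ elements of $A$.\qed

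\section{Almost invariant vectors from small doubling}\label{sec:entropy}

For a vector $\xi$ in a unitary representation of $\Gamma$, write
\[
\Sigma(\xi,\delta)=\{\gamma\in\Gamma\mid\|\gamma\xi-\xi\|\leq\delta\}.
\]
This set is symmetric, contains $1$, and satisfies $\Sigma(\xi,\delta)^t\subset\Sigma(\xi,t\delta)$.

All random variables take finitely many values. We write $\HH$ for entropy and $\II$ for mutual information. The squared Hellinger distance is at most the relative entropy. Hence, if $V$ has law $p$, and law $p_y$ given $Y=y$, then
\begin{equation}\label{eq:hell}
\EE\|\sqrt{p_Y}-\sqrt p\|_2^2\leq\II(Y;V).
\end{equation}

Throughout this section $\Gamma$ is an arbitrary group, $D\geq1$, and $A$ is a finite nonempty set with $|A^2|\leq e^D|A|$. The letter $X$ denotes a uniform element of $A$, independent of everything else.

\begin{prop}\label{prop:almost}
For $0<\delta\leq1$ there are $2\leq d=O(D\log(2D/\delta))$ and a random element $U$ of $\Gamma$ such that the law $p$ of $UX$ satisfies
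\[
\HH(UX)\leq\log|A|+d\qquad\text{and}\qquad|\Sigma(\sqrt p,\delta)|\geq e^{-d}|A|,
\]
where $\Gamma$ acts on $\ell^2(\Gamma)$ by left translations.
\end{prop}

\subsection{States}

A \emph{state} is a pair $s=(Y,U)$ of jointly distributed random elements of $\Gamma$. Define
\[
a(s)=\II(Y;U),\qquad b(s)=\II(Y;YU),\qquad\nu(s)=\bigl(\sqrt{a(s)}+\sqrt{b(s)}\bigr)^2,
\]
\[
\chi(s)=2\HH(UX\mid Y)-\HH(Y)-\log|A|.
\]
Informally, $\nu$ measures how much $Y$ moves $U$, and $\chi$ measures how far the state has drifted from $A$. Passing to $(Y^{-1},YU)$ exchanges $a$ and $b$ and preserves $\chi$. We have
\begin{equation}\label{eq:lower}
\HH(UX\mid Y)\geq\log|A|\qquad\text{and}\qquad\HH(UX\mid Y)\geq\HH(Y)-\nu(s),
\end{equation}
the latter because $\HH(UX\mid Y)\geq\HH(U\mid Y)=\HH(YU)-b\geq\HH(Y\mid U)-b=\HH(Y)-a-b$. In particular $\chi+\nu\geq0$.

\begin{lem}\label{lem:split}
Let $s$ be a state with $\nu=\nu(s)>0$ and $\chi=\chi(s)$, and let $0<\omega\leq1/4$. Then one of the following holds.
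\begin{enumerate}
\item[i)] There is a state $s^*$ with $\nu(s^*)\leq(1-\omega)\nu$ and $\chi(s^*)\leq\chi+2\nu$.
\item[ii)] There are a state $s_1$, a random state $s_2$ and $\beta\in[3/2,4]$ with
\[
\nu(s_1)\leq\beta\nu,\qquad\EE\nu(s_2)\leq(1+\sqrt\omega)^2\nu/\beta,\qquad\chi(s_1)+\EE\chi(s_2)\leq2\chi+2\nu .
\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $a\leq b$. Let $Y$ and $Y'$ be conditionally independent copies given $U$, and put
\[
Z=YU,\qquad T=Y'Y^{-1},\qquad c=\II(Y;Y')\leq a,\qquad z=\II(T;Z)+c .
\]
Exchanging $Y$ and $Y'$ shows that $(T,Z)$ and $(T^{-1},TZ)$ have the same law. Also,
\begin{equation}\label{eq:ZX}
\HH(ZX)=\HH(UX\mid Y)+\II(Y;ZX)\leq\HH(UX\mid Y)+b .
\end{equation}
Define $u$ by $2z=(1+u)\nu$.

Suppose first that $u<-\omega$. Given $(Y,Y')$, sample $Z^*$ from the conditional law of $Z$ given only $T$. Let $U^*=Y^{-1}Z^*$ and $s^*=(Y,U^*)$. The map $(Y,Y',Z^*)\mapsto(Y',Y,TZ^*)$ preserves the joint law and fixes $U^*$. So $(Y,U^*)$ and $(Y',U^*)$ have the same law, and submodularity gives $\HH(Y,Y',U^*)+\HH(U^*)\leq2\HH(Y,U^*)$. Here
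\begin{align*}
\HH(Y,Y',U^*)&=\HH(Y,Y')+\HH(Z\mid T)=2\HH(Y)+\HH(Z)-z,\\
2\HH(Y,U^*)&=\HH(Y,U^*)+\HH(Y,Z^*)=2\HH(Y)+\HH(U^*)+\HH(Z)-a(s^*)-b(s^*).
\end{align*}
Hence $a(s^*)+b(s^*)\leq z$, and $\nu(s^*)\leq2z\leq(1-\omega)\nu$. Since $\HH(U^*X\mid Y)\leq\HH(ZX)$, \eqref{eq:ZX} gives $\chi(s^*)\leq\chi+2b$. This is (i).

Now suppose that $u\geq-\omega$. Let $s_1=(T,Z)$, let $s_2$ be $(Y,U)$ conditioned on the value of $T$, and let $\beta=2(1+u)$. Then $\nu(s_1)=4\II(T;Z)\leq\beta\nu$. From $\HH(T)+\HH(Y\mid T)=2\HH(Y)-c$ and \eqref{eq:ZX} we get $\chi(s_1)+\EE\chi(s_2)\leq2\chi+2b+c\leq2\chi+2\nu$. Next, $\II(Y,Y';Z)=b+\II(Y';U\mid Y)=a+b-c$, and so
\[
\EE a(s_2)=\II(Y;U\mid T)\leq\II(Y,Y';U)\leq2a,\qquad\EE b(s_2)=\II(Y;Z\mid T)=a+b-z .
\]
Put $\kappa=(\sqrt b-\sqrt a)/\sqrt\nu\in[0,1]$. Then $2a=(1-\kappa)^2\nu/2$ and $a+b-z=(\kappa^2-u)\nu/2$. In particular $u\leq\kappa^2\leq1$, so $\beta\in[3/2,4]$. By Minkowski's inequality,
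\[
\beta\,\EE\nu(s_2)\leq(1+u)\bigl(1-\kappa+\sqrt{\kappa^2-u}\bigr)^2\nu .
\]
For $u\leq0$ the right side is at most $(1+\sqrt\omega)^2\nu$. For $u\geq0$ we have $\sqrt{\kappa^2-u}\leq\kappa-u/2$, so it is at most $(1+u)(1-u/2)^2\nu\leq\nu$. This is (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:almost}}

Put $\lambda=\delta^2/32$, $c=1/2800$, $M=24D/c^2$ and $\eta=\lambda^2/(2M)$. The function $\psi(z)=-\log(1+\sqrt{D/z})$ is negative, increasing and concave. Define
\[
\Phi(s)=\chi(s)+\nu(s)+M\psi(\nu(s)+\eta).
\]
By \eqref{eq:lower} this is bounded below. Fix a state $s=(Y,U)$ with $\Phi(s)\leq\inf\Phi+\lambda$, and write $\nu=\nu(s)$. A pair of independent uniform elements of $A$ has $\chi\leq2D$ and $\nu\leq D$, so $\Phi(s)\leq4D+M\psi(2D)$. As $\psi(4D)-\psi(2D)>1/8$, it follows that
\[
\nu\leq4D\qquad\text{and}\qquad\chi(s)\leq d_0:=4D-M\psi(\eta)=O(D\log(2D/\delta)).
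\]

We claim that $\nu\leq\lambda$. Suppose not. Let $\rho=\sqrt{\nu/D}\leq2$, and apply Lemma \ref{lem:split} with $\omega=(c\rho)^2$. For $z\geq\nu/4$ we have $M\psi(z+\eta)\leq M\psi(z)+M\eta/(2z)\leq M\psi(z)+\nu$. The function $g(t)=\psi(\nu e^t)$ satisfies
\[
g'(t)=\frac1{2(1+\rho e^{t/2})},\qquad g''(t)=-\frac{\rho e^{t/2}}{4(1+\rho e^{t/2})^2}.
\]
Thus $g'\leq1/2$ everywhere, $g'\geq1/6$ for $t\leq0$, and $g''\leq-\rho/200$ for $|t|\leq\log4$. In case (i) of the lemma,
\[
\Phi(s^*)-\Phi(s)\leq3\nu-M\omega/6=-\nu .
\]
In case (ii), since $(\log\beta)^2\geq1/7$,
\[
g(\log\beta)+g(2\sqrt\omega-\log\beta)-2g(0)\leq\sqrt\omega-\rho/1400=-c\rho .
\]
Jensen's inequality and $\rho\geq\nu/(2D)$ then give
\[
\tfrac12\bigl(\Phi(s_1)+\EE\Phi(s_2)\bigr)-\Phi(s)\leq4\nu-Mc\rho/2\leq-\nu .
\]
Both cases contradict the choice of $s$, and the claim follows.

Let $V=UX$, and let $p$ and $p'$ be the laws of $V$ and $YV$. Both $\II(Y;V)$ and $\II(Y;YV)$ are at most $\lambda$. By \eqref{eq:lower},
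\[
\HH(V),\ \HH(YV)\leq\log|A|+d_0+2,\qquad\HH(Y)\geq\log|A|-d_0 .
\]
Two applications of \eqref{eq:hell} give $\EE\|Y\sqrt p-\sqrt{p'}\|^2\leq4\lambda$. Let $S$ be the set of values $y$ of $Y$ with $\|y\sqrt p-\sqrt{p'}\|\leq\delta/2$. The event $F=\{Y\notin S\}$ has probability at most $1/2$, and $S^{-1}S\subset\Sigma(\sqrt p,\delta)$.

It remains to bound $|S|$ from below. We have $\HH(Y\mid F)\leq\HH(YV\mid F)+\II(Y;V\mid F)$, and $\HH(YV\mid F^c)\geq\log|A|$. Therefore
\[
\Pr[F]\bigl(\HH(Y\mid F)-\log|A|\bigr)\leq\HH(YV)-\log|A|+\II(Y;V)\leq d_0+3 .
\]
Combining this with $\HH(Y)\leq\log2+\Pr[F^c]\log|S|+\Pr[F]\HH(Y\mid F)$ gives $|S|\geq e^{-4d_0-8}|A|$. Take $d=4d_0+8$.\qed

\section{From almost invariant vectors to subgroups}\label{sec:exact}

Now let $\Gamma$ have exponent $r$, and fix a unitary representation of it.

\begin{prop}\label{prop:exact}
There is $C_0=C_0(r)$ with the following property. Let $d\geq2$ and $0<\delta_0\leq d^{-C_0}$. If $\Sigma=\Sigma(\xi_0,1/2)$ is finite and $|\Sigma(\xi_0,\delta_0)|\geq e^{-d}|\Sigma|$, then $\Sigma$ contains a subgroup of order at least $e^{-2d}|\Sigma|$.
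\end{prop}

In a Lie group of dimension $s$, shrinking a small ball by the factor $e^{-J}$ costs about $e^{-Js}$ in volume. The next lemma says that in bounded exponent the cost does not depend on $J$.

\begin{lem}\label{lem:step}
There is $C_1=C_1(r)$, and for every $J\geq1$ there is $C_2=C_2(r,J)\geq J$, with the following property. Let $s\geq1$, and let $m\geq(2s)^{C_2}$ be an integer. Suppose that $\delta>0$, that $S=\Sigma(\xi,\delta)$ is finite, and that $|S^t|\leq t^s|S|$ for $2\leq t\leq m$. Then there is $\xi'$ with
\[
\|\xi'-\xi\|\leq m\delta\qquad\text{and}\qquad|\Sigma(\xi',e^{-J}\delta)|\geq e^{-C_1s}|S| .
\]
\end{lem}

We first deduce Proposition \ref{prop:exact} and Theorem \ref{thm:freiman}, and then prove the lemma.

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Put $J=8C_1+2$, $m=\lceil(16d)^{C_2}\rceil$ and $\ell=\log m\geq J$. Choose $C_0$ so that $dm^2\delta_0\leq10^{-4}$. For a vector $\xi$ and $\delta>0$, let
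\[
\Psi(\xi,\delta)=\log\frac{|\Sigma|}{|\Sigma(\xi,\delta)\cap\Sigma|}+100d\|\xi-\xi_0\|+d(\delta/\delta_0)^{1/\ell}.
\]
All three terms are nonnegative, and $\Psi(\xi_0,\delta_0)\leq2d$. Take $(\xi,\delta)$ with $\Psi(\xi,\delta)\leq\min\{2d,\inf\Psi+0.01\}$. Then $\|\xi-\xi_0\|\leq1/50$ and $\delta\leq2^\ell\delta_0\leq m\delta_0$, so $dm\delta\leq10^{-4}$ and $\Sigma(\xi,m\delta)\subset\Sigma$. The set $S=\Sigma(\xi,\delta)$ has $|S|\geq e^{-2d}|\Sigma|$.

Let $\sigma=\frac d\ell(\delta/\delta_0)^{1/\ell}\leq2d$. For $2\leq t\leq m$, comparison with $\Psi(\xi,t\delta)$ gives
\[
\log(|S^t|/|S|)\leq\sigma\ell(t^{1/\ell}-1)+0.01\leq2\sigma\log t+0.01 .
\]
If $\sigma>1/4$, Lemma \ref{lem:step} applies with $s=4\sigma$. The resulting set $\Sigma(\xi',e^{-J}\delta)$ lies in $\Sigma$, and so
\[
\Psi(\xi',e^{-J}\delta)-\Psi(\xi,\delta)\leq4C_1\sigma+0.01-\sigma\ell(1-e^{-J/\ell})\leq4C_1\sigma+0.01-\sigma J/2<-0.01 .
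\]
This is impossible. Hence $\sigma\leq1/4$, and $|S^2|<\frac32|S|$.

By an argument of Freiman, $S^2\subset\Sigma$ is now a subgroup. Indeed, for $x=ab\in S^2$ with $a,b\in S$, the sets $a^{-1}S$ and $bS$ lie in $S^2$, so $|S\cap xS|>|S|/2$. Thus $x^{-1}S$ meets $yS$ for all $x,y\in S^2$, which means that $xy\in S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:freiman}]
Apply Proposition \ref{prop:almost} with $D=\log K$ and $\delta=(2D)^{-C}$. If $C=C(r)$ is large enough, then $\delta\leq(12d)^{-C_0}$ and $d=O_r(D\log2D)$. Since $p\leq1/|A|$, Markov's inequality shows that $B=\{v\mid p(v)\geq e^{-10d}/|A|\}$ has $p(B)\geq9/10$. Also $|B|\leq e^{10d}|A|$.

Let $\Sigma=\Sigma(\sqrt p,1/2)$. For $\gamma\in\Sigma$, the total variation distance between $\gamma p$ and $p$ is at most $1/2$, so $\Pr[\gamma UX\in B]\geq2/5$. These probabilities sum to $|B|$ over $\gamma\in\Gamma$. Hence $|\Sigma|\leq3|B|\leq e^{12d}|\Sigma(\sqrt p,\delta)|$. Proposition \ref{prop:exact} gives a subgroup $H\subset\Sigma$ with $e^{-25d}|A|\leq|H|\leq3|B|$.

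For some value $u$ of $U$, at least $\frac25|H||A|$ pairs $(h,x)\in H\times A$ have $hux\in B$. So for some $v\in B$, the set $A_0=A\cap u^{-1}Hv$ has size at least $\frac25|H||A|/|B|\geq e^{-O(d)}|A|$. Elements $x\in A$ from distinct left cosets of $u^{-1}Hu$ give disjoint subsets $xA_0$ of $A^2$. Thus $A$ meets at most $Ke^{O(d)}$ of these cosets.
\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}

Rescale $\xi$ so that $\delta=1$. Choose an integer $I=I(J)$ with $14\cdot2^{-I/2}\leq e^{-J}$, and set
\[
k=\lceil1200s\rceil,\qquad\theta=4^{-I}/k,\qquad\tau=4\cdot2^{-I}/k .
\]

\subsubsection{A nearly harmonic vector}

Minimize
\[
\frac1{|S|}\Bigl(\sum_{\gamma\in G}\|\gamma\xi'-\xi'\|^2+2|S\setminus G|\Bigr)+m^{-2}\|\xi'-\xi\|^2
\]
over symmetric subsets $G\subset S$ and vectors $\xi'$. The minimum is attained, and comparison with $(S,\xi)$ shows that it is at most $1$. Hence $|G|\geq|S|/2$ and $\|\xi'-\xi\|\leq m$. Write $b(\gamma)=\gamma\xi'-\xi'$ for $\gamma\in\Gamma$. Then $\|b(\gamma)\|^2\leq2$ on $G$, as otherwise we could remove $\gamma^{\pm1}$ from $G$.

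Below, $\EE_\gamma$ denotes the average over $G$. Put $v=\EE_\gamma b(\gamma)$. Stationarity in $\xi'$ reads $2|G|v/|S|=m^{-2}(\xi'-\xi)$, so $\|v\|\leq1/m$. Let $\beta=b-v$, which has mean zero and norm at most $2$ on $G$. Define
\[
B_1=\EE_\gamma\,\beta(\gamma)\beta(\gamma)^*,\qquad\calP(B)=\EE_\gamma\,\gamma B\gamma^{-1},\qquad B_t=\frac1t\sum_{j=0}^{t-1}\calP^j(B_1).
\]
Each $B_t$ is a positive operator of finite rank and trace at most $2$. In the unnormalized Hilbert--Schmidt norm, $\|\calP(B_t)-B_t\|_{\hs}\leq4/t$, and thus
\begin{equation}\label{eq:inv}
\EE_\gamma\|\gamma B_t\gamma^{-1}-B_t\|_{\hs}^2=2\langle B_t-\calP(B_t),B_t\rangle_{\hs}\leq16/t .
\end{equation}

\subsubsection{Entropy bounds the covariance}

Let $W_t=\gamma_1\cdots\gamma_t$, where the $\gamma_i$ are independent and uniform in $G$. Put $\Delta_t=\HH(W_t)-\HH(W_{t-1})=\II(\gamma_1;W_t)$, and call $t$ \emph{good} if $t\Delta_t\leq3s$. For an integer $T\geq2$ with $T^2\leq m$, the growth assumption gives
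\[
\sum_{T\leq t<T^2}\Delta_t\leq\HH(W_{T^2})-\HH(W_1)\leq2s\log T+\log2\leq3s\log T .
\]
So $[T,T^2)$ contains a good integer. Let $C_3=C_3(r)\geq3$ be an integer to be fixed later. If $C_2$ is large enough in terms of $I$ and $C_3$, we can choose good integers $t_0,\dots,t_I$ with
\[
t_0\geq\theta^{-C_3},\qquad t_{i+1}\geq t_i^4,\qquad t_I^2\leq m .
\]
We claim that
\begin{equation}\label{eq:CR}
\tr\bigl((B_t+\theta)^{-1}B_1\bigr)\leq288s\qquad\text{for }t\in\{t_0,\dots,t_I\}.
\end{equation}

The martingale $M_t=\sum_{j=1}^tW_{j-1}\beta(\gamma_j)$ has covariance $tB_t$, and $\|b(W_t)-M_t\|\leq t/m\leq\sqrt\theta$. For $\gamma\in G$ put
\[
\zeta=(B_t+\theta)^{-1}\beta(\gamma),\qquad y=\langle\beta(\gamma),\zeta\rangle=\langle B_t\zeta,\zeta\rangle+\theta\|\zeta\|^2\leq4/\theta .
\]
The trace in \eqref{eq:CR} is $\EE_\gamma y$. By \eqref{eq:inv}, those $\gamma$ with $\|\gamma B_t\gamma^{-1}-B_t\|>\theta$ contribute at most $64/(t\theta^3)\leq64$ to it.

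Fix any other $\gamma$. The variable $\langle M_t,\zeta\rangle$ has mean $0$ and second moment at most $ty$. Given $\gamma_1=\gamma$, it has mean $y$ and second moment at most $y^2+t\langle\gamma B_t\gamma^{-1}\zeta,\zeta\rangle\leq5ty$. The variable $F=\langle b(W_t),\zeta\rangle$ differs from it by at most $\sqrt y$, and is a function of $W_t$. Let $p$ be the law of $W_t$, let $p_\gamma$ be its law given $\gamma_1=\gamma$, and let $h_\gamma=\|\sqrt{p_\gamma}-\sqrt p\|_2$. The Cauchy--Schwarz inequality gives
\[
y-2\sqrt y\leq|\EE_{p_\gamma}F-\EE_pF|\leq h_\gamma\bigl(\|F\|_{L^2(p_\gamma)}+\|F\|_{L^2(p)}\bigr)\leq6h_\gamma\sqrt{ty}.
\]
So $y\leq8+72th_\gamma^2$. By \eqref{eq:hell}, $\EE_\gamma h_\gamma^2\leq\Delta_t\leq3s/t$, and \eqref{eq:CR} follows.

Now let $R=(B_{t_{i+1}}+\theta)^{-1}$. By \eqref{eq:inv} and the resolvent identity, $\|\calP(R)-R\|\leq4\theta^{-2}t_{i+1}^{-1/2}\leq4/t_i$. Hence $\|\calP^j(R)-R\|\leq4$ for $j<t_i$. Since $G$ is symmetric, $\tr(R\,\calP^j(B_1))=\tr(\calP^j(R)B_1)$. Therefore
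\begin{equation}\label{eq:CR2}
\tr\bigl((B_{t_{i+1}}+\theta)^{-1}B_{t_i}\bigr)\leq288s+8\leq k/4 .
\end{equation}

\subsubsection{A nearly invariant subspace of small dimension}

We show that $B=B_{t_0}$ has fewer than $k$ eigenvalues in $[\tau,\infty)$. Otherwise, take a $k$-dimensional subspace on which $B\geq\tau$, and let $D_i$ be the compression of $B_{t_i}+4^i\theta$ to it. For a positive invertible operator, the inverse of a compression, extended by zero, is dominated by the inverse of the operator. So \eqref{eq:CR2} gives $\tr(D_{i+1}^{-1}D_i)\leq k/4+k/4$. By the AM--GM inequality, $\det D_i\leq2^{-k}\det D_{i+1}$. As $\tr D_I\leq3$, we obtain $\tau^k\leq\det D_0\leq(3\cdot2^{-I}/k)^k$, a contradiction.

Consequently, some open subinterval of $[\tau,2\tau]$ of length $\tau/k$ contains no eigenvalue of $B$. Let $\Pi$ be the spectral projection for the eigenvalues above this gap. Its rank is less than $k$. Computing in an eigenbasis of $B$ gives $\|[\gamma,\Pi]\|_{\hs}\leq\frac k\tau\|[\gamma,B]\|_{\hs}$. Also $1-\Pi\leq3\tau(B+\theta)^{-1}$. By \eqref{eq:inv} and \eqref{eq:CR},
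\[
\EE_\gamma\|[\gamma,\Pi]\|^2\leq\frac{16k^2}{\tau^2t_0},\qquad\EE_\gamma\|(1-\Pi)\beta(\gamma)\|^2\leq3\cdot2^{-I}.
\]
By Markov's inequality, there is $G_1\subset G$ with $|G_1|\geq|G|/2$ on which
\[
\|[\gamma,\Pi]\|\leq\frac{8k}{\tau\sqrt{t_0}}\leq8\theta^{C_3/2-2},\qquad\|(1-\Pi)\beta(\gamma)\|^2\leq12\cdot2^{-I}.
\]
Fix $C_3$ so large that the first bound is at most $k^{-C_4}\leq1/4$, where $C_4$ is the constant of Lemma \ref{lem:jordan}.

\subsubsection{Using the exponent}

For $g\in\Gamma$, let $E_g=\frac1r\sum_{j=0}^{r-1}g^j$ be the projection onto the vectors fixed by $g$. Note that $E_gb(g)=0$. Lemma \ref{lem:jordan} gives $\alpha\in G_1$ and $e^{-O_r(k)}|G_1|$ elements $\gamma\in G_1$ for which $g=\alpha^{-1}\gamma$ satisfies $\|(1-E_g)\Pi\|\leq1/4$. For each of them, $b(g)=\alpha^{-1}(\beta(\gamma)-\beta(\alpha))$, and so
\[
\|b(g)\|=\|(1-E_g)b(g)\|\leq\tfrac14\|b(g)\|+\|(1-\Pi)b(g)\|\leq\tfrac12\|b(g)\|+2\sqrt{12\cdot2^{-I}} .
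\]
Hence $\|b(g)\|\leq14\cdot2^{-I/2}\leq e^{-J}$. We have found $e^{-O_r(s)}|S|$ elements of $\Sigma(\xi',e^{-J})$, and the implied constant does not depend on $J$.\qed

\section{Counterexamples in unbounded exponent}\label{sec:negative}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Let $c\in\Gamma$ have order $q$, and put $C=\langle c\rangle$ and $\ell=\lfloor\sqrt q\rfloor$. Choose a representative $s_y$ of each $y\in\Gamma/C$, and define $\alpha(\gamma,y)\in\ZZ/q$ by $\gamma s_y=s_{\gamma y}c^{\alpha(\gamma,y)}$. Define permutations of $\Gamma/C\times\ZZ/\ell$ by
\[
f(\gamma)(y,z)=\bigl(\gamma y,\ z+\lfloor\ell\,\alpha(\gamma,y)/q\rfloor\bigr).
\]
We have $\alpha(\gamma_1\gamma_2,y)=\alpha(\gamma_1,\gamma_2y)+\alpha(\gamma_2,y)$. For uniform $\gamma_1$ and $\gamma_2$, the two summands are independent and uniform. So the corresponding fractional parts of $\ell\alpha/q$ are independent and uniform in $\{0,\frac1e,\dots,\frac{e-1}e\}$ for some $e$. Their sum is less than $1$ with probability at least $1/2$, and then the test accepts. Thus $\agr(f)\geq1/2$.

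Let $a=\sigma h$ be an affine action with $\cor(f,a)=\eps$. For fixed $y$, the elements $s_{y'}c^js_y^{-1}$ with $y'\in\Gamma/C$ and $0\leq j<q$ enumerate $\Gamma$. So we can fix a point $x=(y,z)$ and a coset $y'$ such that, with $\gamma_j=s_{y'}c^js_y^{-1}$, the set $E=\{0\leq j<q\mid f(\gamma_j)x=a(\gamma_j)x\}$ has at least $\eps q$ elements.

Let $d$ be the length of the $h(C)$-orbit of $h(s_y^{-1})x$. Then $a(\gamma_i)x=a(\gamma_j)x$ if and only if $i\equiv j\pmod d$. On the other hand, $f(\gamma_i)x=f(\gamma_j)x$ if and only if $\lfloor\ell i/q\rfloor=\lfloor\ell j/q\rfloor$. These two equivalence relations coincide on $E$. So $E$ has at most $\min\{d,\ell\}$ classes, each of size at most $q/(\ell d)+1$. It follows that $\eps\leq1/\ell+\ell/q\leq3/\sqrt q$.
\end{proof}

\appendix
\section{Nearly invariant subspaces in bounded exponent}\label{sec:jordan}

We keep the notation $E_g$ from Section \ref{sec:exact}. The proof below combines a determinant with a polynomial in the trace, of the kind that Blichfeldt used to bound the orders of linear groups.

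\begin{lem}\label{lem:jordan}
There is $C_4=C_4(r)\geq2$ with the following property. Let $\Gamma$ have exponent $r$ and act unitarily on a Hilbert space. Let $k\geq2$, and let $\Pi$ be an orthogonal projection of rank at most $k$. Let $G\subset\Gamma$ be finite and nonempty, with $\|[\gamma,\Pi]\|\leq k^{-C_4}$ for all $\gamma\in G$. Then there is $\alpha\in G$ such that $\|(1-E_{\alpha^{-1}\gamma})\Pi\|\leq1/4$ for at least $e^{-O_r(k)}|G|$ elements $\gamma\in G$.
\end{lem}

\begin{proof}
Let $V$ be the range of $\Pi$ and $N=\dim V$; we may assume that $N\geq1$. Let $M_\gamma$ be the compression of $\gamma$ to $V$. For $\alpha,\gamma\in G$ and $g=\alpha^{-1}\gamma$, put
\[
F(\alpha,\gamma)=\frac1r\sum_{j=0}^{r-1}(M_\alpha^*M_\gamma)^j .
\]
Both $\|F(\alpha,\gamma)-\Pi E_g\Pi\|$ and $\|[E_g,\Pi]\|$ are $O_r(k^{-C_4})$. So the self-adjoint operator $\Pi E_g\Pi$ on $V$ is nearly idempotent. Let $\kappa(\alpha,\gamma)$ be the number of its eigenvalues below $1/2$, and let $\eta=k^{-C_4/2}$. For large $C_4$, both $\Pi E_g\Pi$ and $F(\alpha,\gamma)$ are within $\eta$ of an orthogonal projection of $V$ of corank $\kappa(\alpha,\gamma)$.

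The function $\kappa$ is symmetric and vanishes on the diagonal. If $\kappa(\alpha,\gamma)=0$, then $\|(1-E_g)\Pi\|^2=\|\Pi-\Pi E_g\Pi\|\leq\eta\leq1/16$. Let $G_0\subset G$ be a maximal subset on which $\kappa\geq1$ off the diagonal. By maximality and the pigeonhole principle, it suffices to prove that $|G_0|\leq e^{O_r(k)}$. All matrices below are indexed by $G_0\times G_0$. Recall that the rank of an entrywise product is at most the product of the ranks.

Each row of the matrix $(N-\tr F(\alpha,\gamma))$ is a polynomial of degree less than $r$ in the entries of $M_\gamma$. So its rank is at most $R=rk^{2r}$. It differs from the integer matrix $\kappa$ by at most $k\eta$ in each entry. Therefore a $2R\times2R$ submatrix of $\kappa$ has all singular values at most $2Rk$, and $R$ of them at most $2Rk\eta$. For large $C_4$ its determinant has absolute value less than $1$, and so it vanishes. Thus $\kappa$ has rank less than $2R$.

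Next,
\[
\det F(\alpha,\gamma)=r^{-N}\prod_{\zeta^r=1,\ \zeta\neq1}\det(M_\alpha^*M_\gamma-\zeta).
\]
Apply the Cauchy--Binet formula to the product of the block row $(M_\alpha^*,\,-\zeta)$ and the block column with entries $M_\gamma$ and $1$. It shows that each factor, as a matrix in $(\alpha,\gamma)$, has rank at most $\binom{2N}N\leq4^k$. Put $j=\lceil k/\log k\rceil$ and
\[
Z(\alpha,\gamma)=\det F(\alpha,\gamma)\prod_{i=1}^{j}\Bigl(1-\frac{\kappa(\alpha,\gamma)}i\Bigr).
\]
The rank of $Z$ is at most $\rho=4^{rk}(2R)^j=e^{O_r(k)}$, and this bound does not involve $C_4$.

For large $C_4$, the diagonal entries of $Z$ have absolute value at least $(1-\eta)^k\geq1/2$. An off-diagonal entry vanishes if $\kappa\leq j$. If $\kappa>j$, then $F(\alpha,\gamma)$ has more than $j$ singular values that are at most $\eta$. The entry is then bounded in absolute value by
\[
\binom{\kappa-1}j(1+\eta)^k\eta^j\leq4^ke^{-C_4k/2}\leq\frac1{4\rho},
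\]
again for large $C_4$. A principal submatrix of $Z$ of order $\rho+1$ would thus be strictly diagonally dominant, and hence invertible. So $|G_0|\leq\rho$.
\end{proof}

\end{document}
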